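\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\To}{\longrightarrow}
\newcommand{\st}{\stackrel}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cond}{\mathfrak{c}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title{Triangulated categories without models at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80, 55P42, 16G50}
\keywords{Triangulated category, stable model category, Toda bracket, Cohen--Macaulay module, orbit category}

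\begin{abstract}
For every prime $p$ and every $r\geq 2$ we construct a finite triangulated category of characteristic $p^r$ with no non-trivial exact functor to or from a topological triangulated category. For odd $p$ this solves a problem of Schwede. We determine all positive characteristics in which such categories exist and, for finite categories at odd primes, the possible ground rings and the least number of indecomposable objects.
\end{abstract}
\maketitle

\section{Introduction}

A triangulated category is \emph{topological} if it is exact equivalent to a full triangulated subcategory of the homotopy category of a stable model category. Muro \cite{Mur} found the first triangulated category which is not topological: the category of finitely generated free $\Z/4$-modules. Muro, Schwede and Strickland \cite{MSS} extended the example to local rings with maximal ideal $(2)\neq0$ of square zero, and proved a much stronger property. Every exact functor from such a category to a topological one, or in the opposite direction, is \emph{trivial}, i.e.\ it sends all objects to zero. We call a non-zero triangulated category with this property \emph{totally exotic}. Their examples rest on an exact triangle whose first two maps are multiplication by $2$, and no such triangle of non-zero objects exists for an odd prime \cite[Remark 12]{MSS}.

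In this paper we construct totally exotic categories at all primes.

Let $R$ be a commutative ring. In an $R$-linear triangulated category the translation functor $\Sigma$ is required to be $R$-linear. Such a category is \emph{finite} if it is idempotent complete, its morphism modules have finite length, and it has finitely many indecomposable objects up to isomorphism. We say that $z\in R$ \emph{kills} $X$ if $z\cdot 1_X=0$, and we write $X/z$ for a cone of $z\cdot 1_X$. The \emph{characteristic} of the category is the non-negative generator of the ideal of integers which kill all objects.

\begin{thm}\label{main}
Let $p$ be any prime and let $R$ be a commutative local ring with maximal ideal $(p)$ and $p^r=0\neq p^{r-1}$, $r\geq2$, for instance $R=\Z/p^r$. There is a totally exotic finite $R$-linear triangulated category $\C{E}(R)$ on which $R$ acts faithfully. Moreover, $p\cdot 1_{X/p}\neq0$ for every non-zero object $X$ of $\C{E}(R)$.
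\end{thm}

The category is constructed in Section \ref{cats} and the proof is finished in Section \ref{hopf}. For $p$ odd, the equation $p\cdot 1_{X/p}=0$ holds in all topological triangulated categories, and Schwede asked whether it holds in all triangulated categories \cite[Open problem 6]{Sch}. Theorem \ref{main} gives a negative answer for every odd prime. In his terminology $\C{E}(R)$ has $p$-order $1$, the least possible value, while topological categories have $p$-order at least $p-1$ \cite{Sch2}.

Muro's example has one indecomposable object. At odd primes the optimal number is two.

\begin{thm}\label{two}
For every odd prime $p$ there is a totally exotic finite $\Z/p^2$-linear triangulated category with exactly two indecomposable objects. No totally exotic finite triangulated category of odd characteristic has only one.
\end{thm}

The hypotheses of Theorem \ref{main} are also sharp.

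\begin{thm}\label{sharp}
\begin{enumerate}
\item Let $n\geq 2$. There is a totally exotic triangulated category of characteristic $n$ if and only if $p^2$ divides $n$ for every prime $p$ dividing $n$.
\item Let $R$ be a commutative ring in which every maximal ideal $\m$ containing $2$ satisfies $\dim_{R/\m}\m/\m^2\leq1$, for instance any $\Z[\frac12]$-algebra or Dedekind domain. There is a totally exotic finite $R$-linear triangulated category if and only if $R$ has a maximal ideal $\m$ such that $R/\m^2$ contains no field.
\end{enumerate}
\end{thm}

The proofs of these two theorems are completed in Section \ref{opt}. The `if' part of (2) holds for all commutative rings. We do not know whether the `only if' part holds without the hypothesis at $2$, or without finiteness.

Several other non-topological triangulated categories have been found since \cite{MSS}. Rizzardo and Van den Bergh \cite{RV} constructed one over a field of characteristic zero. D\'{\i}az Cabrera and Muro \cite{DM} constructed a finite non-topological pretriangulated category over any algebraically closed field, and He and Le \cite[Theorem 5.6]{HL} proved its octahedral axiom. Zhang \cite{Zha} gave examples over any non-zero commutative ring whose small thick subcategories have dg enhancements. None of these is totally exotic. The last ones contain algebraic subcategories, and a non-zero triangulated category over a field always has non-trivial exact functors to and from topological ones (Proposition \ref{field}). As far as we know, the categories of \cite{MSS} were the only known totally exotic examples.

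Our method is to start from an algebraic triangulated category and to change the morphisms $p\cdot 1_X$ while keeping the radical unchanged. The main point is that the octahedral axiom survives this operation (Theorem \ref{transfer}). This needs an argument, since the axiom does not follow from the other ones \cite{CIL}. The operation explains the observation in \cite[Remark 8]{MSS} that $\Z/4$ and $\F_2[\varepsilon]/(\varepsilon^2)$ can be treated by the same proof. From \cite{Mur,MSS} we borrow the device of discarding contractible summands when checking the axioms, and from \cite{MSS} the use of Hopf maps.

\section{Triangulated categories with the same radical}\label{same}

We use Neeman's form of the axioms \cite[1.1.2 and 1.3.13]{Nee}. A \emph{candidate triangle} $(f,g,h)$ is a diagram
$$X\st{f}\To Y\st{g}\To Z\st{h}\To\Sigma X$$
with $gf=0$, $hg=0$ and $(\Sigma f)h=0$. Its \emph{translate} is $(-g,-h,-\Sigma f)$. The \emph{mapping cone} of a morphism $(u,v,w)\colon(f,g,h)\to(f',g',h')$ is the candidate triangle with maps
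\begin{equation}\label{cone}
\begin{pmatrix}-g&0\\ v&f'\end{pmatrix},\qquad
\begin{pmatrix}-h&0\\ w&g'\end{pmatrix},\qquad
\begin{pmatrix}-\Sigma f&0\\ \Sigma u&h'\end{pmatrix}.
\end{equation}
A triangulated structure is a class of candidate triangles, called \emph{exact}, which is closed under isomorphisms, translation and its inverse, contains the triangles $X\st{1}\to X\to0\to\Sigma X$, contains a triangle starting with any given morphism, and satisfies the following axiom.
\begin{itemize}
\item[$(*)$] Given exact triangles $(f,g,h)$, $(f',g',h')$ and morphisms $u,v$ with $vf=f'u$, there is $w$ such that $(u,v,w)$ is a morphism of triangles with exact mapping cone.
\end{itemize}
Direct sums and summands of exact triangles are exact \cite[1.2.1 and 1.2.3]{Nee}.

We call a candidate triangle \emph{split} if it is isomorphic to a direct sum of iterated translates of triangles $X\st{1}\to X\to0\to\Sigma X$. Any morphism from or to a split triangle is null-homotopic, and homotopic morphisms have isomorphic mapping cones \cite[\S1.3]{Nee}.

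In a Krull--Schmidt category every morphism is isomorphic to $1\oplus j$ with $j$ in the radical. An identity summand of one of the maps of a candidate triangle gives a split summand of the triangle, because consecutive composites vanish. Hence every candidate triangle is the direct sum of a split one and one whose three maps are radical.

\begin{thm}\label{transfer}
Let $\C{A}$ be a Krull--Schmidt category with an automorphism $\Sigma$. Let $J$, $K_0$, $K_1$ be $\Sigma$-invariant ideals such that
$$\rad\C{A}=J\oplus K_0=J\oplus K_1,$$
and let $\pi_i\colon\C{A}\to\C{T}_i=\C{A}/K_i$ be the projections. If $(\C{T}_0,\Sigma)$ is triangulated, then $(\C{T}_1,\Sigma)$ has a triangulated structure in which $\pi_1j$ has the same cone as $\pi_0j$ for every $j\in J$.
\end{thm}

\begin{proof}
The functor $\pi_i$ is full, reflects isomorphisms, and maps $J$ bijectively onto $\rad\C{T}_i$. In particular, an equation between morphisms of $J$ can be checked in either $\C{T}_0$ or $\C{T}_1$.

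Call a morphism $f$ of $\C{A}$ \emph{tame} if $f-fgf\in J$ for some $g$. This property depends only on $f$ modulo $J$. It is invariant under isomorphisms and under $\Sigma$, and it holds for a direct sum of morphisms if and only if it holds for the summands. A tame radical morphism lies in $J$, since $1-gf$ is then invertible. Every morphism of $\C{T}_i$ has a tame lift, since it is isomorphic to $1\oplus\pi_ij$ with $j\in J$ and isomorphisms lift.

Call a candidate triangle in $\C{A}$ \emph{good} if its three maps are tame and its image in $\C{T}_0$ is exact. By the previous remarks, a good triangle is the direct sum of a split triangle and a good triangle with maps in $J$. We declare the exact triangles of $\C{T}_1$ to be those isomorphic to images of good triangles. This class contains the split triangles and is closed under isomorphisms, direct sums, translation and its inverse.

Let $j\in J$. Complete $\pi_0j$ to an exact triangle and decompose it into a split triangle and one with radical maps. The second summand lifts to a candidate triangle with maps in $J$. Lifting also the isomorphisms which give the decomposition, we obtain a good triangle whose first map lifts $\pi_0j$. This map is tame and radical, so it is $j$. This proves the claim on cones. After adding split triangles, it also shows that every morphism of $\C{T}_1$ starts an exact triangle.

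Next we check that $\C{T}_1(W,-)$ and $\C{T}_1(-,W)$ take exact triangles to long exact sequences. By duality and translation it is enough to consider a good triangle $(f,g,h)$ with maps in $J$ and a morphism $W\to Y$ of $\C{T}_1$ annihilated by $\pi_1g$. Let $a$ be a tame lift of this morphism. Then $ga\in J\cap K_1=0$, so $\pi_0a=\pi_0(fb)$ for some $b$. Thus $a$ is radical and tame, so $a\in J$, and therefore $a=fb$.

We now prove $(*)$ for the images of two good triangles $(f,g,h)$ and $(f',g',h')$ with maps in $J$. Choose tame lifts $u,v$ of the two given morphisms. Then $vf=f'u$, since both sides lie in $J$ and agree in $\C{T}_1$. By $(*)$ in $\C{T}_0$, the pair $(\pi_0u,\pi_0v)$ has a completion with exact mapping cone. Let $w$ be a tame lift of its third component. The equations $wg=g'v$ and $h'w=(\Sigma u)h$ are equations in $J$ which hold in $\C{T}_0$, so $(u,v,w)$ is a morphism of triangles in $\C{A}$. Modulo $J$, each matrix in \eqref{cone} has only one non-zero entry, and this entry is tame. Hence the mapping cone of $(u,v,w)$ is good, and its image in $\C{T}_1$ is exact.

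Finally, take arbitrary exact triangles $M\oplus S$ and $M'\oplus S'$ in $\C{T}_1$, with $M,M'$ as in the previous paragraph and $S,S'$ split. The pair $(u,v)$ is a $2\times2$ matrix of commutative squares. Complete the entry from $M$ to $M'$ to a morphism $\varphi$ with exact mapping cone.

The three other entries can also be completed to morphisms of triangles. To see this we may assume that the source or the target is one of the three kinds of translates of $X\st{1}\to X\to0\to\Sigma X$. In four of these six cases $w$ is determined by the required equations and satisfies them. If the source is $X\to0\to\Sigma X\st{1}\to\Sigma X$, then $f'u=0$ and we need $w$ with $h'w=\Sigma u$. If the target is $0\to Y'\st{1}\to Y'\to0$, then $vf=0$ and we need $w$ with $wg=v$. In both cases $w$ exists by the long exact sequences.

The resulting completion of $(u,v)$ is homotopic to $\varphi\oplus0$. Its mapping cone is therefore the direct sum of the mapping cone of $\varphi$, the translate of $S$, and $S'$, so it is exact.
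\end{proof}

From now on $O$ denotes a complete discrete valuation ring with uniformizer $p$ and residue field $k$. For an indecomposable object $X$ we write $k_X=\End(X)/\rad\End(X)$.

\begin{prop}\label{twist}
Let $\C{T}_0$ be a finite $O$-linear triangulated category and let $s$ be a natural endomorphism of its identity functor such that:
\begin{enumerate}
\item $\Sigma(s_X)=s_{\Sigma X}$ for all $X$;
\item each $s_X$ is radical, and $s$ annihilates all radical morphisms;
\item if $X$ is indecomposable and $s_X\neq0$, then $k_X$ is a separable field extension of $k$.
\end{enumerate}
Then there is a finite $O$-linear triangulated category $\C{T}$ with the same objects, the same residue rings $k_X$, the same radical, the same action of $\Sigma$ on objects and the same cones of radical morphisms as $\C{T}_0$, in which $p\cdot 1_X$ is the radical morphism $p\cdot1_X+s_X$ of $\C{T}_0$.
\end{prop}

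\begin{proof}
Write $\C{P}(\Lambda)$ for the category of finitely generated projective $\Lambda$-modules. We may assume that $\C{T}_0=\C{P}(\Lambda_0)$ for a basic $O$-algebra $\Lambda_0$ of finite length, and that $\Sigma$ is restriction of scalars along an $O$-algebra automorphism $\sigma$. Then $s$ is a central element of $\Lambda_0$ with
$$\sigma(s)=s,\qquad s\in\rad\Lambda_0,\qquad s\cdot\rad\Lambda_0=0.$$

The ring $B=\Lambda_0/\Ann(s)$ is the product of the fields $k_X$ with $s_X\neq0$. It lifts functorially to a finite \'etale $O/p^2$-algebra $\tilde B$, and multiplication by $p$ induces an isomorphism $B\cong p\tilde B$. In the fibre product $\hat\Lambda=\Lambda_0\times_B\tilde B$ consider the ideals
$$J=\rad\Lambda_0\times0,\qquad K_0=0\times p\tilde B,\qquad K_1=\{(-sb,pb)\mid b\in B\}.$$
We have $\rad\hat\Lambda=\rad\Lambda_0\times p\tilde B=J\oplus K_0=J\oplus K_1$ and $\hat\Lambda/K_0=\Lambda_0$. The automorphism $\sigma$ acts on $B$, hence on $\tilde B$ and on $\hat\Lambda$, and it preserves the three ideals. Theorem \ref{transfer}, applied to $\C{A}=\C{P}(\hat\Lambda)$, triangulates $\C{T}=\C{P}(\hat\Lambda/K_1)$. The last assertion holds because $(p,p)\equiv(p+s,0)$ modulo $K_1$.
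\end{proof}

\begin{rem}
For $\C{T}_0=\C{P}(\F_2[\varepsilon]/(\varepsilon^2))$ and $s=\varepsilon$ we recover Muro's category. Over $\F_p$ with $p$ odd, the translation functor sends $\varepsilon$ to $-\varepsilon$ \cite[Remark 8]{MSS}, so condition (1) fails. The examples of the next section are chosen to avoid this sign.
\end{rem}

\section{The triangulated categories}\label{cats}

A \emph{Serre functor} on a finite $O$-linear triangulated category $\C{T}_0$ is a self-equivalence $S$ with perfect pairings $\C{T}_0(Y,SX)\times\C{T}_0(X,Y)\to O[\frac1p]/O$ such that
$$\pair{gb,f}=\pair{g,bf},\qquad\pair{(Sa)g,f}=\pair{g,fa}.$$
It supplies the endomorphisms needed in Proposition \ref{twist}. They are the connecting maps of Auslander--Reiten triangles.

\begin{prop}\label{socle}
Let $S$ be a Serre functor on $\C{T}_0$. Let $X$ be an indecomposable object which is the source or the target of a non-zero radical morphism. Assume that $k_X$ is commutative and that there is an isomorphism $v\colon SX\to X$ such that $a\mapsto v(Sa)v^{-1}$ induces the identity of $k_X$. Then the identity functor has a natural endomorphism which is non-zero on $X$, is zero on the other indecomposables, and satisfies condition {\rm(2)} of Proposition \ref{twist}.
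\end{prop}

\begin{proof}
Choose a non-zero $O$-linear form $\lambda\colon\End(X)\to O[\frac1p]/O$ which factors through $k_X$, and define $u\colon X\to SX$ by $\pair{u,f}=\lambda(f)$. If $a$ is a radical morphism with target $X$, then $\pair{ua,f}=\lambda(af)=0$ for all $f$, so $ua=0$. Similarly $(Sa)u=0$ if $a$ is radical with source $X$. For $a\in\End(X)$ we have $\lambda(af)=\lambda(fa)$, hence $ua=(Sa)u$.

Thus $s_X=vu$ is non-zero, central in $\End(X)$, and annihilated on both sides by radical morphisms. The first hypothesis on $X$ then shows that $s_X$ is not invertible. Its extension by zero is natural, because all morphisms between non-isomorphic indecomposables are radical.
\end{proof}

Let $R$ be as in Theorem \ref{main}. By Cohen's structure theorem, $R\cong O/p^r$ for some $O$ as above. Put $A=O[x]/(f)$, where
$$f=\begin{cases}x^2-2^{2r+1}&\text{if }p=2,\\ x(x-p)(x+p^{r-1})&\text{if $p$ is odd,}\end{cases}$$
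and let $d=\deg f$. This is a reduced complete local hypersurface ring of dimension one, with maximal ideal $\n=(p,x)$ and $A/pA=k[x]/(x^d)$. For $p=2$ its normalization is $\bar A=O[\sqrt2]$, with $x=2^r\sqrt2$. For $p$ odd it is $\bar A=O^3$, with $x=(0,p,-p^{r-1})$.

Let $\C{C}$ be the stable category of maximal Cohen--Macaulay $A$-modules. It is an $A$-linear Krull--Schmidt triangulated category. We use the following standard facts.
\begin{itemize}
\item $\C{C}$ is equivalent to the quotient of $D^b(\operatorname{mod}A)$ by the perfect complexes. For finitely generated modules $M,M'$ and $n\geq2$, we have $\C{C}(M,\Sigma^nM')=\Ext^n_A(M,M')$ \cite{Buc}.
\item $\Sigma^2$ is isomorphic to the identity, and a maximal Cohen--Macaulay module without free summands has constant Betti numbers \cite{Eis}.
\item The identity functor is a Serre functor. This is Auslander's duality in dimension one, see \cite[Lemma 3.10]{Yos}.
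\item $\C{C}$ has finitely many indecomposables provided the Drozd--Roiter conditions hold: $\bar A$ is generated by three elements over $A$, and $(\n\bar A+A)/A$ is cyclic \cite[Chapter 4]{LW}.
\end{itemize}
These two conditions hold in our case. The $O$-module $\bar A$ is free of rank $d\leq3$. For $p=2$ the $O$-module $\bar A/A$ is cyclic, and hence so are its submodules. For $p$ odd, $\n\bar A=p\bar A$ has $O$-basis $p,\ x,\ (0,0,p)$, and the first two elements lie in $A$.

\begin{prop}\label{cm}
Let $N$ be the ideal $\n$, regarded as an object of $\C{C}$.
\begin{enumerate}
\item The annihilator of $\C{C}$ in $O$ is $p^rO$.
\item Every cone $X/p$ is a direct sum of copies of $N$ and $\Sigma N$.
\item $\End(N)\cong k[y]/(y^2)$.
\item $N\cong\Sigma N$ if and only if $p=2$.
\end{enumerate}
In particular, the indecomposable objects killed by $p$ are $N$ and $\Sigma N$.
\end{prop}

\begin{proof}
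(1) It is known that the annihilator in $A$ is the conductor $\cond=A:\bar A$, see \cite{Ese}. We recall the argument. A surjection $e\colon A^n\to X$ onto a maximal Cohen--Macaulay module extends to a surjection $\bar A^n\to\bar AX$, which has an $\bar A$-linear section $t$. For $c\in\cond$, the map $ct$ sends $X$ into $A^n$, and $e\circ(ct)=c\cdot1_X$. Conversely, if $c\cdot1_{\bar A}$ factors through a free module, then $c\in\cond\bar A=\cond$.

For $p=2$ it is clear that $\cond\cap O=2^rO$. For $p$ odd, the primitive idempotent of $\bar A$ attached to a root $\rho$ of $f$ is $g(x)/f'(\rho)$, where $g=f/(x-\rho)$ is monic of degree two. Hence $p^j\in\cond$ if and only if all three $f'(\rho)$ divide $p^j$. Their valuations are $r$, $2$ and $r$.

(2) The cone $X/p$ is the module $X/pX$, which is a direct sum of modules $V_j=k[x]/(x^j)$ with $1\leq j\leq d$. The module $V_d=A/pA$ is zero in $\C{C}$. The short exact sequences $\n\hookrightarrow A\twoheadrightarrow V_1$ and $V_{d-1}\hookrightarrow V_d\twoheadrightarrow V_1$ give
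$$V_1\cong\Sigma N,\qquad V_{d-1}\cong N.$$
Since $d\leq3$, these are all the modules which can occur.

(3) Put $y=x^{d-1}/p$ and $A'=A+Oy$. The formulas for $f$ give $y\notin A$, $y\n\subset\n$ and $y^2\in\n$. Since $(A:\n)/A\cong\Ext^1_A(k,A)\cong k$, it follows that $\End_A(\n)=A'$. This is a local ring with $A'/\n=k[y]/(y^2)$. The ideal $\n$ kills $V_1\cong\Sigma N$, so $\End(N)$ is a quotient of $A'/\n$. On the other hand, $\n$ is indecomposable and minimally generated by two elements, so all its Betti numbers are $2$. Therefore
$$\End(N)\cong\C{C}(k,\Sigma^2k)=\Ext^2_A(k,k)=k^2,$$
and (3) follows.

(4) For $p=2$ we have $N\cong V_1\cong\Sigma N$. For $p$ odd, $\Sigma N\cong\Sigma^{-1}V_2$ is the ideal $(p,x^2)=pA'$. The $A$-modules $\n$ and $A'$ are indecomposable and $\n$ is not free. So $N\cong\Sigma N$ would imply $\n\cong A'$ as modules, i.e.\ $\n=tA'$ for some $t\in\n\subset p\bar A$. The length of $A'/tA'$ is the valuation of the determinant of $t$, which is at least $3$. But $A'/\n$ has length $2$.

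The last assertion follows from (2) and (3), since an object $X$ killed by $p$ is a direct summand of $X/p$.
\end{proof}

Proposition \ref{socle}, with $S$ the identity, gives a non-zero radical endomorphism $s_N$. If $p$ is odd we put $s_{\Sigma N}=\Sigma(s_N)$. In both cases we let $s$ be zero on the remaining indecomposables.

This $s$ commutes with $\Sigma$. For $p$ odd this is because $\Sigma^2\cong 1$. For $p=2$, the functor $\Sigma$ acts on the line $\rad\End(N)=ky$ by a scalar of square $1$ in $k$, and such a scalar equals $1$.

\begin{defn}
We define $\C{E}(R)$ as the triangulated category obtained from $\C{C}$ and $s$ by Proposition \ref{twist}.
\end{defn}

\begin{prop}\label{ER}
The category $\C{E}(R)$ is finite and $R$-linear, $R$ acts faithfully on it, and no non-zero object is killed by $p$.
\end{prop}

\begin{proof}
On $N$ and $\Sigma N$ we now have $p\cdot1=s\neq0$ and $p^2\cdot1=0$. On the other indecomposables the morphisms $p^j\cdot1$, $j\geq1$, are the same as in $\C{C}$. Since $r\geq2$, the claims follow from Proposition \ref{cm}.
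\end{proof}

The smallest examples come from the Dynkin diagram $G_2$.

\begin{prop}\label{G2}
For every odd prime $p$ there is a finite $\Z/p^2$-linear triangulated category with exactly two indecomposable objects, neither of which is killed by $p$.
\end{prop}

\begin{proof}
Let $K=\F_{p^3}$ and let $H=\left(\begin{smallmatrix}\F_p&0\\K&K\end{smallmatrix}\right)$, a hereditary $\F_p$-algebra of type $G_2$. Its indecomposable projectives $P$ and $Q$ have endomorphism rings $\F_p$ and $K$. Let $\nu$ be the Serre functor of $\C{D}=D^b(\operatorname{mod}H)$ and let $\tau=\nu\Sigma^{-1}$. The indecomposables of $\C{D}$ are the pairwise non-isomorphic objects $\tau^jP$ and $\tau^jQ$, $j\in\Z$, and only finitely many of them are modules \cite{DR,Hap}.

By Keller's theorem \cite[\S4]{Kel}, the orbit category of the derived category of a hereditary algebra under a standard self-equivalence is triangulated if every orbit of indecomposables contains at least one module and at most finitely many. So $\C{T}_0=\C{D}/\tau$, with morphism spaces $\bigoplus_j\C{D}(X,\tau^jY)$, is triangulated. It is Calabi--Yau of dimension one, so that $\Sigma$ is a Serre functor \cite[\S8]{Kel}. It is finite, with two indecomposables $P$ and $Q$, and there is a non-zero morphism between them. Since $k_P=\F_p$ and $k_Q=K$ are not isomorphic, $\Sigma P\cong P$ and $\Sigma Q\cong Q$ in $\C{T}_0$.

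We claim that the automorphism of $k_Q=K$ induced by $\Sigma$ is trivial. The algebra $H\otimes K$ is the path algebra of a quiver of type $D_4$. The module $Q\otimes K$ is the sum of three indecomposable projectives, which lie in different $\tau$-orbits and correspond to the primitive idempotents of $K\otimes K$. A non-trivial automorphism of $K$ permutes these idempotents non-trivially, so $\Sigma$ would permute the three orbits non-trivially. This is impossible, since $\Sigma X\cong\tau^{-3}X$ for all $X$ in type $D_4$.

Proposition \ref{socle}, with $O=\Z_p$ and $S=\Sigma$, thus applies to both $P$ and $Q$. Let $s$ be the sum of the two resulting natural endomorphisms. For every $f\colon X\to\Sigma X$ we have
$$\pair{\Sigma(s_X),f}=\pair{1,fs_X}=\pair{1,s_{\Sigma X}f}=\pair{s_{\Sigma X},f},$$
so $s$ commutes with $\Sigma$. In the category given by Proposition \ref{twist} we have $p\cdot1=s\neq0$ on both indecomposables, and $p^2\cdot1=0$.
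\end{proof}

\section{Hopf maps and Toda brackets}\label{hopf}

For $p=2$ the following definition is due to Muro, Schwede and Strickland \cite{MSS}.

\begin{defn}
Let $Y\st{p}\to Y\st{i_Y}\to Y/p\st{q_Y}\to\Sigma Y$ be an exact triangle. A \emph{$p$-Hopf map} for $Y$ is a morphism $\eta\colon\Sigma Y\to Y$ with $2\eta=0$, $p\eta=0$ and $p\cdot1_{Y/p}=i_Y\eta q_Y$.
\end{defn}

For $p$ odd, $Y$ has a $p$-Hopf map if and only if $p$ kills $Y/p$. Exact functors preserve $p$-Hopf maps. Every object of a topological triangulated category has a $p$-Hopf map, by \cite[Proposition 15]{MSS} for $p=2$ and by \cite[Proposition 5]{Sch} for $p$ odd.

The next proposition expresses the classical fact that a Toda bracket $\pair{p,a,p}$ can be computed from the cone of either of its outer maps.

\begin{prop}\label{toda}
Let $\eta\colon\Sigma Y\to Y$ satisfy $2\eta=0$ and $p\eta=0$. Then $\eta$ is a $p$-Hopf map if and only if
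\begin{equation}\label{todaeq}
pc=i\circ\Sigma^{-1}(qc)\circ\eta
\end{equation}
for every exact triangle $W\st{p}\to W\st{i}\to C\st{q}\to\Sigma W$ and every $c\colon\Sigma Y\to C$.
\end{prop}

\begin{proof}
Let $a\colon Y\to W$ satisfy $pa=0$. Choose any $\bar a\colon Y/p\to W$ with $\bar ai_Y=a$ and any $c\colon\Sigma Y\to C$ with $qc=\Sigma a$. The pair $(-\Sigma^{-1}c,\bar a)$ extends to a morphism of exact triangles from $(i_Y,q_Y,-p)$ to $(-\Sigma^{-1}q,p,i)$. Its third component $t\colon\Sigma Y\to W$ satisfies
$$tq_Y=p\bar a,\qquad it=pc.$$
By exactness, each of the equations $(t-a\eta)q_Y=0$ and $i(t-a\eta)=0$ says that $t-a\eta$ is divisible by $p$. Hence
$$p\bar a=a\eta q_Y\quad\Longleftrightarrow\quad pc=ia\eta.$$
If $\eta$ is a $p$-Hopf map, the left equation always holds, and we obtain \eqref{todaeq} by taking $a=\Sigma^{-1}(qc)$. For the converse take $W=Y/p$, $a=i_Y$ and $\bar a=1$.
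\end{proof}

\begin{prop}\label{orth}
Let $\C{T}$ be a non-zero finite triangulated category in which no indecomposable object has a $p$-Hopf map. Then $\C{T}$ is totally exotic.
\end{prop}

\begin{proof}
Let $F\colon\C{T}\to\C{U}$ be any exact functor and let $B$ be an object of $\C{U}$ with a $p$-Hopf map $\eta$. We claim that the homological functor $H=\C{U}(\Sigma B,F-)$ is zero.

The formula $b\mapsto\Sigma^{-1}(b)\eta$ defines a natural transformation $\epsilon\colon H\Sigma\to H$ with $2\epsilon=0$ and $p\epsilon=0$. By Proposition \ref{toda} in $\C{U}$, for every exact triangle $W\st{p}\to W\st{i}\to C\st{q}\to\Sigma W$ in $\C{T}$ we have
$$p\cdot 1_{H(C)}=H(i)\,\epsilon_W\,H(q).$$

Homological functors are flat modules over $\C{T}$ \cite[Lemma 2.7]{Kra}. Since $\C{T}$ is finite, these are flat modules over an Artinian ring, hence direct sums of finitely generated indecomposable projectives \cite{Bas}. So if $H\neq0$, it has a direct summand $\C{T}(\Sigma Y,-)$ with $Y$ indecomposable. Composing $\epsilon$ with the inclusion and the projection of this summand gives a natural transformation $\C{T}(\Sigma Y,\Sigma-)\to\C{T}(\Sigma Y,-)$ with the same properties. By Yoneda's lemma it is $b\mapsto\Sigma^{-1}(b)\eta'$ for some $\eta'\colon\Sigma Y\to Y$. Proposition \ref{toda} in $\C{T}$ shows that $\eta'$ is a $p$-Hopf map. This contradiction proves the claim.

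If $\C{U}$ is topological, we may take $B=\Sigma^{-1}FX$ for any $X$, and we get $1_{FX}=0$. If $G\colon\C{S}\to\C{T}$ is exact and $\C{S}$ is topological, we may take $F$ to be the identity and $B=\Sigma^{-1}GX$, and we get $1_{GX}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $p$ acts nilpotently on $\C{E}(R)$, the cone $X/p$ is non-zero whenever $X$ is. By Proposition \ref{ER}, $p$ does not kill it. It remains to verify the hypothesis of Proposition \ref{orth}, and for $p$ odd we have just done so.

Let $p=2$. In $\C{E}(R)$ the $O$-algebra $\End(N)$ has length two and $2\cdot1_N\neq0$, so $\End(N)=O/4$. Recall also that $\Sigma N\cong N$. Let $W$ be any indecomposable not isomorphic to $N$. Such objects exist by Proposition \ref{cm}(1), since $r\geq2$. Take an exact triangle
$$W\st{2}\To W\st{i}\To C\st{q}\To\Sigma W.$$
As $s_W=0$, the object $C$ is the same as in $\C{C}$, so it is a non-zero sum of copies of $N$. Thus $\C{E}(R)(N,C)$ is a non-zero free $O/4$-module. On the other hand $2$ annihilates $\C{E}(R)(N,W)$, because $2\cdot1_N=s_N$ and all morphisms $N\to W$ are radical.

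Suppose that $N$ has a $2$-Hopf map $\eta$. It is a $2$-torsion element of a free $O/4$-module, so it is divisible by $2$. Since $2i=0$, equation \eqref{todaeq} gives $2c=0$ for all $c\colon\Sigma N\to C$. This contradicts the freeness above.

Suppose that $W$ has a $2$-Hopf map $\eta$. It is not invertible, since $2\eta=0$ and $2\cdot1_W\neq0$, so it is radical. Given $a\colon N\to W$, we have $2ia=0$, hence by freeness $ia=2c=i\eta qc$ for some $c\colon N\to C$. Then $a-\eta qc$ is divisible by $2$, so it is zero. Thus every morphism $N\to W$ factors through $\eta$. Since $\Sigma N\cong N$, every morphism $N\to\Sigma^mW$ factors through $\Sigma^m\eta$. The radical is nilpotent, so all these morphisms vanish. By exactness $\C{E}(R)(N,C)=0$, again a contradiction.
\end{proof}

\section{Ground rings and the number of objects}\label{opt}

We begin with two elementary observations. The first one is well known. If $z$ is an element of the ground ring of a pretriangulated category, i.e.\ one in which the octahedral axiom is not required, then
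\begin{equation}\label{square}
z^2\cdot1_{X/z}=0.
\end{equation}
Indeed, let $i$ and $q$ be the maps of the defining triangle. Since $zi=0$ we have $z\cdot1_{X/z}=aq$ for some $a$, and $zq=0$.

\begin{prop}\label{field}
Suppose that a triangulated category $\C{T}$ has a non-zero object $X$ whose endomorphism ring contains a field as a unital subring. Then $\C{T}$ has a non-trivial exact functor to a topological triangulated category, and also one from a topological triangulated category.
\end{prop}

\begin{proof}
Let $L$ be the prime field contained in $\End(X)$. The derived category $D(L)$ is topological. It is the category of graded vector spaces, and its exact triangles are the long exact sequences, all of which split. Therefore $W\mapsto\bigoplus_n\C{T}(X,\Sigma^nW)$ is an exact functor $\C{T}\to D(L)$, and it is non-zero on $X$. Likewise, the additive functor $D^b(\operatorname{mod}L)\to\C{T}$ which sends $\Sigma^nL$ to $\Sigma^nX$ is exact.
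\end{proof}

The length count in the next proof is also used in \cite[Proposition 3.1]{Dim}.

\begin{proof}[Proof of Theorem \ref{two}]
In the category of Proposition \ref{G2} no non-zero cone $X/p$ is killed by $p$. It is therefore totally exotic by Proposition \ref{orth}.

Suppose now that $\C{T}$ is finite and totally exotic, with a single indecomposable $X$ and odd characteristic. The ring $\Lambda=\End(X)$ is local and Artinian, so the characteristic is a power of an odd prime $p$. By Proposition \ref{field}, $p\neq0$ in $\Lambda$.

Let $\ell$ be the length of $\Lambda$ as a right module, and let $s$ generate a minimal right ideal. The cone of $s$ is $X^a$ for some $a$, and applying $\C{T}(X,-)$ to its triangle gives $a\ell=2(\ell-1)$. Hence $\ell\leq2$. As $p$ is a non-zero nilpotent element, $\ell=2$ and $\rad\Lambda=p\Lambda$. Taking $s=p$ we get $X/p\cong X$. The map $X\to X/p$ is neither zero nor invertible, so it is $p$ times an isomorphism. Hence there is an exact triangle $X\st{p}\to X\st{p}\to X\to\Sigma X$. For $p$ odd this forces $X=0$ \cite[Remark 12]{MSS}, a contradiction.
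\end{proof}

\begin{prop}\label{m2}
Let $(R,\m)$ be a commutative Artinian local ring such that $\m$ is principal or $2$ is invertible. Every non-zero finite $R$-linear triangulated category has a non-zero object killed by $\m^2$.
\end{prop}

\begin{proof}
Elements $z\in\m$ are nilpotent, so $X/z\neq0$ whenever $X\neq0$. If $\m=(z)$ we are done by \eqref{square}.

Assume that $2$ is invertible. Write the category as $\C{P}(\Lambda)$ and let $\ell$ be the dimension of $\Lambda/\m\Lambda$ over $R/\m$. Choose a finite \'etale local $R$-algebra $R'$ whose residue field $k'$ has more than $2\ell$ elements. If $R/\m$ is infinite we take $R'=R$.

By \cite[Theorem 4.1]{Bal}, the modules over a stably separable exact monad on an idempotent complete pretriangulated category form a pretriangulated category. For the monad $-\otimes_RR'$, this shows that $\C{T}'=\C{P}(\Lambda\otimes_RR')$ is an $R'$-linear pretriangulated category. It has at most $\ell$ indecomposables, and its objects are projective over $\Lambda$. So it suffices to find an indecomposable of $\C{T}'$ killed by $\m^2$.

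Suppose that there is none. Let $x_1,\dots,x_n$ generate $\m$. For each indecomposable $X$ of $\C{T}'$, the $R'$-module $M_X=\m^2R'\cdot1_X$ is non-zero, hence so is $M_X/\m M_X$. The class of $(\sum c_jx_j)^2\cdot1_X$ in this $k'$-vector space is a quadratic function of the residue classes of $c_1,\dots,c_n\in R'$. This function is non-zero, because its polarization takes the values $2x_ix_j\cdot1_X$, which span $M_X/\m M_X$. Composing with a suitable linear form, we obtain a non-zero quadratic form on $(k')^n$ for each $X$.

The product of these forms has degree at most $2\ell<|k'|$, so it is non-zero at some point. This gives $z\in\m R'$ such that $z^2$ kills no indecomposable of $\C{T}'$, which contradicts \eqref{square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(1) A finite product of totally exotic categories is totally exotic. So if $n=\prod p^{r_p}$ with all $r_p\geq2$, we can take $\prod\C{E}(\Z/p^{r_p})$.

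Conversely, let $\C{T}$ have characteristic $n$, and suppose that $p$ divides $n$ but $p^2$ does not. Choose $X$ not killed by $n/p$. Then $p\cdot1_X$ is not invertible, so $X/p\neq0$. This object is killed by $n$ and by $p^2$, hence by $p$. By Proposition \ref{field}, $\C{T}$ is not totally exotic.

(2) Suppose that $R/\m^2$ contains no field. Then $R/\m$ has positive characteristic $p$, and $p\notin\m^2$. Choose an ideal $I$ with $\m^2\subset I\subset\m$ such that $p$ is a basis of the vector space $\m/I$. The ring $R/I$ satisfies the hypothesis of Theorem \ref{main} with $r=2$, and $\C{E}(R/I)$ is the desired category.

Conversely, suppose that $R/\m^2$ contains a field for every maximal ideal $\m$, and let $\C{T}$ be a non-zero finite $R$-linear triangulated category. The ring $R$ acts through an Artinian quotient, and $\C{T}$ is a product of categories over the local factors of this quotient. By the hypothesis on $R$, Proposition \ref{m2} applies to any non-zero factor. It gives a non-zero object $X$ killed by $\m^2$ for some maximal ideal $\m$. Then $\End(X)$ contains a field, and $\C{T}$ is not totally exotic by Proposition \ref{field}.
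\end{proof}

\end{document}
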